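\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[all]{xy}

\newcommand{\Mf}{\mathfrak{M}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\sig}{\sigma}
\newcommand{\Sig}{\Sigma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\tet}{\theta}
\newcommand{\ol}{\overline}
\newcommand{\ch}{\mathbf{1}}
\newcommand{\br}{\vspace{3 mm}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\diam}{diam}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
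\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Minimal systems with bounded independence]
{The structure of minimal dynamical systems with bounded independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The independence number of a dynamical system is the largest number of
disjoint closed sets which admit an infinite independence set. It equals one
exactly when the system is tame. We show, for every acting group and without
assuming metrizability, that a minimal system with independence number
$k<\infty$ is, up to a strongly proximal extension, an extension of degree at
most $k$ of an equicontinuous extension of a strongly proximal system. For every
generating random walk this extension is regular, and the system has at most $k$
ergodic stationary measures. A metric system of this kind with an invariant
measure is almost everywhere at most $k$-to-1 over its maximal equicontinuous
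factor, which proves a conjecture of Huang, Lian, Shao and Ye. For $k=1$ we
obtain a sharper form of Glasner's structure theorem, valid for all tame minimal
systems, and the uniqueness of their stationary measures.
\end{abstract}

\thanks{{\em 2020 Mathematics Subject Classification} 37B05, 37A15, 60B15}

\maketitle

\tableofcontents

\section*{Introduction}

By a dynamical system $(X,\Ga)$ we mean an action of an abstract group $\Ga$ by
homeomorphisms on a compact Hausdorff space $X$. A metric system is {\em tame}
when its enveloping semigroup contains no copy of $\beta\N$; see \cite{GM}.
Kerr and Li \cite{KL} gave this notion a combinatorial form, which makes sense
for every $X$. Call a tuple $(A_1,\dots,A_n)$ of subsets of $X$
{\em independent} if it has an infinite independence set, that is, if there are
distinct $\ga_1,\ga_2,\dots\in\Ga$ with
$$
\ga_1^{-1}A_{s_1}\cap\dots\cap\ga_t^{-1}A_{s_t}\ne\emptyset
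\qquad\text{for all $t$ and all $s\in\{1,\dots,n\}^t$}.
$$
Let the {\em independence number} $\ind(X)$ be the supremum of the $n\ge2$ for
which some $n$ pairwise disjoint closed sets form an independent tuple, and put
$\ind(X)=1$ if there is no such $n$. By \cite[Proposition 6.4]{KL}, $X$ is tame
iff $\ind(X)=1$, and $\ind(X)\le k$ iff $X$ has no essential $(k+1)$-IT-tuple.

Our starting point is the main theorem of \cite{G07}; see also Huang \cite{H}
and Kerr and Li \cite{KL}.

\begin{thm}\label{old}
For Abelian $\Ga$, a tame metric minimal system is an almost 1-1 extension of
its maximal equicontinuous factor. It is uniquely ergodic, and the factor map is
an isomorphism of measure preserving systems.
\end{thm}

This theorem has been extended in three directions.

The first concerns the group. Glasner \cite{G18} replaced commutativity by the
existence of an invariant measure, and Fuhrmann, Glasner, J\"ager and Oertel
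\cite{FGJO} proved that in this case almost every fiber is a singleton. For a
general tame metric minimal system $X$ it is shown in \cite{G18} that a strongly
proximal extension $\tilde X$ of $X$ maps onto a strongly proximal system $Y$,
and that after almost 1-1 modifications of both $\tilde X$ and $Y$ this map
becomes an almost 1-1 extension of an isometric extension. There the
modifications are dispensed with when $\tilde X\to Y$ is open, but Li and Rong
\cite{LR} showed that openness can fail.

The second concerns metrizability. Using a theorem of Basso and Zucker
\cite{BZ}, Hoffmann and Krupi\'nski \cite{HK1,HK2} proved that any tame minimal
system with an invariant measure is uniquely ergodic, and that the map onto its
maximal equicontinuous factor is proximal and is a measure theoretical
isomorphism. The extension of \cite{G18} to non-metrizable systems is mentioned
in \cite{HK2} as an ongoing project of Hoffmann and Zucker.

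The third concerns tameness itself. Huang, Lian, Shao and Ye
\cite[Conjecture 1]{HLSY} conjectured that, for a countable amenable group, a
metric minimal system with $\ind(X)<\infty$ is an almost finite-to-one extension
of its maximal equicontinuous factor. Liu, Xu and Zhang \cite{LXZ} proved this,
with the bound $\ind(X)$ on almost every fiber, for systems which are
incontractible or which have an invariant measure and satisfy the local
Bronstein condition. This covers virtually nilpotent groups. For all countable
amenable groups Liu \cite{L} showed that $\ind(X)$ bounds the size of the
supports of the conditional measures of every invariant measure, and hence the
number of ergodic measures. This does not bound the fibers themselves.

\br

We treat the three directions together. Every minimal system $X$ fits into a
diagram of minimal systems
\begin{equation}\label{diagram}
\xymatrix
{
X & \tilde X \ar[l]_{\eta} \ar[dd]_{\pi} \ar[dr]^{\phi} & \\
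 & & Z \ar[dl]^{\sig}\\
 & Y &
}
\end{equation}
in which $Y$ is strongly proximal, $\eta$ is a strongly proximal extension,
$\pi$ has a relatively invariant measure, and $\sig$ is the largest
equicontinuous extension of $Y$ through which $\pi$ factors. If $X$ has an
invariant measure, one takes for $Y$ a point; then $\tilde X=X$ and $Z$ is the
maximal equicontinuous factor. The main result, Theorem \ref{main}, says that if
$\ind(X)\le k$ then:
\begin{enumerate}
\item[(i)] $\phi$ has degree at most $k$. In the metric case this means that its
generic fiber has at most $k$ points.
\item[(ii)] For every generating random walk on $\Ga$, the same bound holds
almost everywhere with respect to each stationary measure on $Z$, and $X$ has at
most $k$ ergodic stationary measures.
\item[(iii)] If $X$ has an invariant measure, the bound holds almost everywhere
with respect to the Haar measure of the maximal equicontinuous factor.
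\end{enumerate}
There is no assumption on $\Ga$ or on the topology of $X$, and the bounds are
sharp. In non-metrizable spaces ``almost everywhere'' is understood as in
(\ref{reg}) below.

In particular the conjecture of \cite{HLSY} is true. For $k=1$ the structure
theorem of \cite{G18} holds without metrizability and without the almost 1-1
modifications. Moreover the measure theoretical half of Theorem \ref{old} has a
counterpart for systems with no invariant measure: a tame minimal system has a
unique stationary measure, and $\phi$ is an isomorphism of stationary systems
(Theorem \ref{tame}). Uniqueness is classical for particular tame actions, such
as minimal actions on the circle \cite{DKN}.

The proofs use neither the PI tower nor the enveloping semigroup. Two ideas are
borrowed. One is McMahon's lemma on the sections of a closed invariant set
\cite{McM}, together with its use for saturating open sets (see also
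\cite{AMWW}). The other is the construction of independence sets from the
continuity of translations in a compact group, which comes from \cite{FGJO} and
was developed in \cite{HLSY} and \cite{LXZ}.

Section \ref{sur-sec} collects definitions and known facts. In Section
\ref{sat-sec} we show that return times of finitely many open sets can be lifted
through $\phi$. This leads to the key Proposition \ref{key} in Section
\ref{key-sec}. Random walks are the subject of Section \ref{rw-sec}. Section
\ref{main-sec} contains the main theorem, followed by examples which mark its
limits.

\section{A brief review of the notions involved}\label{sur-sec}

All measures are regular Borel probability measures, and $\Mf(X)$ is the space
of measures on $X$ with the weak$^*$ topology. We write $2^X$ for the space of
nonempty closed subsets of $X$. For $\pi:X\to Y$ we put $X_y=\pi^{-1}(y)$ and
$R_\pi=\{(x,x'):\pi(x)=\pi(x')\}$. For a finite set $I$, the fiber product
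$\bigcup_y X_y^I\subset X^I$ is denoted by $X^I_Y$. A general reference is
\cite{Vr}.

A set $E\subset X$ is an {\em IT-set} if, for any distinct
$x_1,\dots,x_n\in E$ with $n\ge2$ and any neighborhoods $U_i$ of $x_i$, the
tuple $(U_1,\dots,U_n)$ is independent. An IT-set has at most $\ind(X)$ points,
and a homomorphism maps IT-sets to IT-sets. Independent tuples will be produced
as follows.

\begin{lem}\label{tree}
Let $U_1,\dots,U_n$, $n\ge2$, be pairwise disjoint open subsets of $X$. Suppose
that certain finite families of nonempty open sets are declared {\em good}, that
the one-term family $(X)$ is good, and that for every good family
$(V_s)_{s\in I}$ there is $\ga\in\Ga$ for which
$(V_s\cap\ga^{-1}U_i)_{s\in I,\,i\le n}$ is good. Then $(U_1,\dots,U_n)$ is
independent.
\end{lem}

\begin{proof}
By induction we get $\ga_1,\ga_2,\dots$ such that all the sets
$\ga_1^{-1}U_{s_1}\cap\dots\cap\ga_t^{-1}U_{s_t}$ are nonempty. The $\ga_t$ are
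distinct because $U_1\cap U_2=\emptyset$.
\end{proof}

Let $\phi:X\to Z$ be a homomorphism of minimal systems. For open $V\subset X$
put
$$
V^\phi=\inte\phi(V).
$$
The map $\phi$ is semiopen, i.e.\ $V^\phi\ne\emptyset$ whenever
$V\ne\emptyset$. Applying this to the open subsets of $V$ we see that
$V\cap\phi^{-1}(V^\phi)$ is dense in $V$, so that
\begin{equation}\label{so}
\ol{V^\phi}=\phi(\ol V).
\end{equation}
Let $\Fcal_\phi$ be the closure in $2^X$ of the set of fibers of $\phi$. It is
invariant, and each of its members lies in a fiber. The {\em degree} of $\phi$
is
$$
\deg\phi=\min\{\card E:E\in\Fcal_\phi\},
$$
all infinite cardinals being written $\infty$. Recall that $\phi$ is
{\em highly proximal} if every nonempty open set contains a fiber.

\begin{lem}\label{deg}
Let $\phi:X\to Z$ be a homomorphism of minimal systems.
\begin{enumerate}
\item If $\deg\phi\ge n$, some fiber contains distinct points $x_1,\dots,x_n$
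such that $\bigcap_iU_i^\phi\ne\emptyset$ for all open sets $U_i\ni x_i$.
\item $\deg\phi=1$ iff $\phi$ is highly proximal.
\item If $X$ is metrizable and $\deg\phi=r<\infty$, then $\phi$ is almost
$r$-to-1: the fibers over a dense $G_\del$ set have exactly $r$ points.
\end{enumerate}
\end{lem}

\begin{proof}
1.\ A decreasing chain in $2^X$ converges to its intersection, so $\Fcal_\phi$
has a member $E$ which is minimal under inclusion. Pick distinct
$x_1,\dots,x_n\in E$ and open $U_i\ni x_i$. There is an open $W\supset E$ such
that every fiber contained in $W$ meets every $U_i$. For otherwise, letting $W$
shrink to $E$, we would find a member of $\Fcal_\phi$ inside some
$E\setminus U_i$. The set $\{z:\phi^{-1}(z)\subset W\}$ is open, nonempty, and
contained in each $\phi(U_i)$.

2.\ If $\Fcal_\phi$ contains one singleton then, by minimality, it contains all
of them. The latter is a restatement of high proximality.

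3.\ The upper semicontinuous map $z\mapsto\phi^{-1}(z)$ is continuous at each
point $z$ of a dense $G_\del$ set. Take $E\in\Fcal_\phi$ with $r$ points and
$\ga_j\in\Ga$ with $\ga_j\phi(E)\to z$. Each $\ga_jE$ is a limit of fibers, so
continuity at $z$ gives $\ga_jE\to\phi^{-1}(z)$. Thus this fiber has at most
$r$, hence exactly $r$, points.
\end{proof}

Given a measure $\nu$ on $Z$, we call $\phi$ {\em $k$-regular for $\nu$} if
\begin{equation}\label{reg}
\nu\big(\phi(A_0)\cap\dots\cap\phi(A_k)\big)=0
\end{equation}
for all pairwise disjoint closed $A_0,\dots,A_k\subset X$. When $X$ is
metrizable, the use of a countable base shows that this holds iff $\nu$-almost
every fiber has at most $k$ points.

\br

A {\em section}, or relatively invariant measure, for $\pi:X\to Y$ is a
continuous equivariant map $y\mapsto\la_y\in\Mf(X)$ with $\la_y(X_y)=1$. If a
section exists, $\pi$ is a {\em RIM extension}. An extension is {\em strongly
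proximal} if the orbit closure of each measure carried by a fiber contains a
point mass. A system is strongly proximal if it is so as an extension of a
point. An extension $\sig:Z\to Y$ is {\em equicontinuous} if the diagonal has a
base of invariant neighborhoods in $R_\sig$. We shall use three known facts.

\smallskip
{\bf (A)} (\cite{G75}) Let $X$ be minimal, let $Q$ be minimal among the nonempty
closed convex invariant subsets of $\Mf(X)$, and let $Y$ be the closure of the
set of extreme points of $Q$. Then $Y$ is minimal and strongly proximal, and
$X\times Y$ has a unique minimal subset $\tilde X$. The projection
$\eta:\tilde X\to X$ is a strongly proximal extension and the projection
$\pi:\tilde X\to Y$ is RIM. Note that $\eta$ is injective on each fiber of
$\pi$, and that $\tilde X$ is metrizable when $X$ is. If $X$ has an invariant
measure $\mu$ we always choose $Q=\{\mu\}$.

\smallskip
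{\bf (B)} (\cite[Chapter V]{Vr}) Every homomorphism $\pi:X\to Y$ of minimal
systems factors as $X\overset\phi\to Z\overset\sig\to Y$, where $\sig$ is the
largest intermediate equicontinuous extension. As a consequence, {\em a
continuous invariant function $D$ on $R_\pi$ which is a pseudometric on each
fiber vanishes on $R_\phi$}. Indeed $\{D=0\}$ is a closed invariant equivalence
relation, and the sets $\{D<\ep\}$ show that the quotient is an equicontinuous
extension of $Y$.

\smallskip
{\bf (C)} (\cite[Chapter V]{Vr}, \cite{G75}) Let $\sig:Z\to Y$ be an
equicontinuous extension of minimal systems. There are a minimal system $\hat Z$,
a compact Hausdorff group $K$ acting freely and continuously on the right of
$\hat Z$ and commuting with $\Ga$, and a closed subgroup $L\subset K$, such that
$Y=\hat Z/K$ and $Z=\hat Z/L$. The map $\sig$ is open. For $\hat z$ over $y$,
the map $g\mapsto\hat zgL$ carries the Haar measure $h_K$ to a measure $h_y$
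with support $Z_y$, and $y\mapsto h_y$ is the only section for $\sig$.

\smallskip
Diagram (\ref{diagram}) is obtained by applying (A) and then (B).

\br

A probability measure $m$ on $\Ga$ is {\em generating} if its support generates
$\Ga$ as a semigroup; this forces $\Ga$ to be countable. A measure $\nu$ on a
system is {\em $m$-stationary} if $\nu=\sum_\ga m(\ga)\ga\nu$. We recall the
basic properties; see for instance \cite{FG}. The stationary measures form a
nonempty compact convex set. Its extreme points are the ergodic ones, and these
are mutually singular. On a minimal system a stationary measure has full
support. If $\nu$ is ergodic, the operator $Pf=\sum_\ga m(\ga)f\circ\ga$ is a
contraction of $L^2(\nu)$ fixing only the constants, so by the mean ergodic
theorem
\begin{equation}\label{met}
\frac1n\sum_{j=1}^nP^jf\to\int f\,d\nu\qquad\text{in }L^2(\nu).
\end{equation}
Finally there is the {\em maximum principle}: if $u$ is bounded and upper
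semicontinuous and $u\le Pu$, then the set where $u$ is maximal is closed and
invariant. On a minimal system $u$ is therefore constant.

\section{On saturation in RIM extensions}\label{sat-sec}

In this section and the next, $\pi:X\to Y$ is a RIM extension of minimal systems
with section $\la$, and $\pi=\sig\circ\phi$ is the factorization (B). We do not
assume that $\pi$ is open. Put
$$
S_y=\supp\la_y,\qquad \Sig_I=\bigcup_{y\in Y}S_y^I\subset X^I_Y .
$$
The sets $\Sig_I$ are invariant; in particular $\bigcup_yS_y$ is dense in $X$.
For open $V\subset X$ the set
$\{y:S_y\cap V\ne\emptyset\}=\{y:\la_y(V)>0\}$ is open. By (C) we have
$\phi_*\la_y=h_y$, whence
\begin{equation}\label{onto}
\phi(S_y)=Z_y\qquad\text{for every }y\in Y.
\end{equation}

The first lemma is McMahon's \cite{McM}. We give the proof in the form needed
here.

\begin{lem}\label{mcm}
Let $\psi:W\to Y$ be a homomorphism with a section $\ka$, where $W$ need not be
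minimal. Let $M$ be a closed invariant subset of
$\{(x,w)\in X\times W:\pi(x)=\psi(w)\}$ and put $M[x]=\{w:(x,w)\in M\}$. If
$\phi(x)=\phi(x')$ and $y=\pi(x)$, then $\ka_y(M[x]\,\triangle\, M[x'])=0$.
\end{lem}

\begin{proof}
The function $c(x)=\ka_{\pi(x)}(M[x])$ is upper semicontinuous. To see this,
choose an open $G\supset M[x]$ with $\ka_{\pi(x)}(\ol G)<c(x)+\ep$. For $x'$
near $x$ we have both $M[x']\subset G$ and $\ka_{\pi(x')}(\ol G)<c(x)+\ep$.
Since $c$ is invariant and $X$ is minimal, $c$ is constant.

The same argument shows that $\ka_y(M[x]\cup M[x'])$ and
$\ka_y(M[x]\cap M[x'])$ are upper semicontinuous functions of
$(x,x')\in R_\pi$. Their sum is the constant $2c$, so both are continuous. Their
difference $\ka_y(M[x]\,\triangle\, M[x'])$ is thus a continuous invariant
pseudometric on the fibers of $\pi$, and (B) applies.
\end{proof}

\begin{lem}\label{down}
Let $(V_j)_{j\in I}$ be a finite family of open subsets of $X$. If
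$\prod_jV_j$ meets $\Sig_I$, then $\prod_jV_j^\phi$ meets $Z^I_Y$.
\end{lem}

\begin{proof}
The set $G=\{y:\la_y(V_j)>0\text{ for all }j\}$ is open and nonempty. By
(\ref{so}), $G\subset\pi(V_j)\subset\ol{\sig(V_j^\phi)}$. As $\sig$ is open,
each $G\cap\sig(V_j^\phi)$ is open and dense in $G$. These finitely many sets
have a common point.
\end{proof}

\begin{thm}\label{sat}
Let $(V_j)_{j\in I}$ and $(U_j)_{j\in I}$ be finite families of open subsets of
$X$. Suppose that the orbit of some point of $Z^I_Y\cap\prod_jV_j^\phi$ meets
$\prod_jU_j^\phi$. Then there is $\ga\in\Ga$ such that
$\prod_j(V_j\cap\ga^{-1}U_j)$ meets $\Sig_I$.
\end{thm}

\begin{proof}
Write $\Sig=\Sig_I$. We claim that for every closed invariant $M\subset X^I_Y$
and all open sets $V_j$,
\begin{equation}\label{claim}
\Sig\cap\prod_jV_j\subset M\quad\Longrightarrow\quad
\Sig\cap\prod_j\phi^{-1}(V_j^\phi)\subset M.
\end{equation}
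It suffices to replace one factor at a time, say the one with index $1$. Let
$J=I\setminus\{1\}$ and $B=\prod_{j\in J}V_j$. We may assume $J\ne\emptyset$,
since otherwise minimality gives the claim. The extension $W=X^J_Y\to Y$ has the
section $\ka_y=\la_y^{\otimes J}$, and $\supp\ka_y=S_y^J$. We regard $M$ as a
subset of $X\times W$.

Let $(x,w)\in\Sig$ lie over $y$, with $\phi(x)\in V_1^\phi$ and $w\in B$. Choose
$x'\in V_1$ with $\phi(x')=\phi(x)$. Although $x'$ need not belong to $S_y$, we
have
\begin{equation}\label{sec}
B\cap S_y^J\subset M[x'].
\end{equation}
In fact, let $w'\in B\cap S_y^J$, and let $V'\times\prod_{j\in J}B_j$ be an open
box around $(x',w')$ contained in $V_1\times B$. The set $G$ of $y'$ such that
$S_{y'}$ meets every $B_j$ is an open neighborhood of $y$. The nonempty open set
$V'\cap\pi^{-1}(G)$ meets some $S_{y'}$, and necessarily $y'\in G$. So the box
meets $\Sig$, and hence $M$. As $M$ is closed, (\ref{sec}) follows.

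By (\ref{sec}) and Lemma \ref{mcm}, the open set $B\setminus M[x]$ is
$\ka_y$-null. It is therefore disjoint from $S_y^J$, and $w\in M[x]$. This proves
(\ref{claim}).

Now consider the relatively open invariant subsets
$$
\Omega_V=\Ga\Big(\Sig\cap\prod_jV_j\Big),\qquad
\Omega_U=\Ga\Big(\Sig\cap\prod_jU_j\Big)
$$
of $\Sig$. By the hypothesis and (\ref{onto}) there is $\ga_0\in\Ga$ for which
$$
\Omega=\Sig\cap\ga_0\prod_j\phi^{-1}(V_j^\phi)\cap\prod_j\phi^{-1}(U_j^\phi)
$$
is nonempty. This set is open in $\Sig$, and by (\ref{claim}) it lies in both
$\ol{\Omega_V}$ and $\ol{\Omega_U}$. Thus $\Omega_V\cap\Omega$ and
$\Omega_U\cap\Omega$ are open and dense in $\Omega$. So
$\Omega_V\cap\Omega_U\ne\emptyset$, which is the assertion.
\end{proof}

\section{A key proposition on independence}\label{key-sec}

\begin{prop}\label{key}
Let $U_1,\dots,U_n$, $n\ge2$, be pairwise disjoint open subsets of $X$. Suppose
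that for some $y_0\in Y$ the set
$$
C=\bigcap_{i=1}^n\ol{U_i^\phi\cap Z_{y_0}}
$$
has positive $h_{y_0}$ measure. Then $(U_1,\dots,U_n)$ is independent.
\end{prop}

\begin{proof}
1.\ Let $\hat Z,K,L$ be as in (C) and fix $\hat z_0\in\hat Z$ over $y_0$. The
closed set $\hat C=\{g\in K:\hat z_0gL\in C\}$ satisfies $\hat CL=\hat C$ and
$h_K(\hat C)>0$. Every $\mathbf z\in Z^I_Y$ can be written as
$\mathbf z=(\hat zg_jL)_{j\in I}$ with $\hat z\in\hat Z$ and $g_j\in K$. Define
$$
\Phi(\mathbf z)=h_K\Big(\bigcap_{j\in I}\hat Cg_j^{-1}\Big).
$$
Multiplying $g_j$ on the right by an element of $L$ does not change
$\hat Cg_j^{-1}$, and a change of $\hat z$ translates the whole intersection on
the right. So $\Phi$ is well defined. It is continuous, because translations act
continuously on $L^1(K)$ and $\hat Z\times K^I\to Z^I_Y$ is a quotient map. It
is unchanged when coordinates are repeated, and it is positive on one-term
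tuples. Moreover,
\begin{equation}\label{Phi}
\Phi(\mathbf z)>0\quad\Longrightarrow\quad
\mathbf z\in\ol{\Ga\mathbf c}\ \text{ for some }\mathbf c\in C^I.
\end{equation}
Indeed, for $g\in\bigcap_j\hat Cg_j^{-1}$ the point
$\mathbf c=(\hat z_0gg_jL)_j$ lies in $C^I$, and $\hat z$ is in the orbit
closure of $\hat z_0g$ since $\hat Z$ is minimal.

\br

2.\ Call a family $(V_s)_{s\in I}$ of open sets good if $\Phi$ is positive at
some point $(z_s)$ of $Z^I_Y\cap\prod_sV_s^\phi$. The family $(X)$ is good. We
verify the inductive condition of Lemma \ref{tree}.

Given such $(V_s)$ and $(z_s)$, let $J=I\times\{1,\dots,n\}$ and define
$\mathbf z\in Z^J_Y$ by $z_{s,i}=z_s$. Then $\Phi(\mathbf z)>0$. Choose open
sets $O_s$ with $z_s\in O_s\subset V_s^\phi$ such that $\Phi$ is positive on all
of
$$
\mathbf O=Z^J_Y\cap\prod_{(s,i)\in J}O_s .
$$
Put $V'_s=V_s\cap\phi^{-1}(O_s)$, so that $\phi(V'_s)=O_s$.

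By (\ref{Phi}) the set $\Ga\mathbf O$, which is open in $Z^J_Y$, contains a
point of $C^J$. By the definition of $C$, this point is in the closure of
$\prod_{(s,i)}(U_i^\phi\cap Z_{y_0})\subset Z^J_Y$. Hence $\Ga\mathbf O$ meets
$\prod_{(s,i)}U_i^\phi$. Theorem \ref{sat} provides $\ga\in\Ga$ such that
$\prod_{(s,i)}(V'_s\cap\ga^{-1}U_i)$ meets $\Sig_J$. By Lemma \ref{down} there
is a point in
$$
Z^J_Y\cap\prod_{(s,i)\in J}(V'_s\cap\ga^{-1}U_i)^\phi\ \subset\ \mathbf O .
$$
At this point $\Phi$ is positive, so $(V_s\cap\ga^{-1}U_i)_{(s,i)\in J}$ is good.
\end{proof}

\begin{cor}\label{generic}
If $\deg\phi\ge n$, some fiber of $\phi$ contains an IT-set with $n$ points. If
$X$ is metrizable, the fibers of $\phi$ over a dense $G_\del$ subset of $Z$ are
IT-sets.
\end{cor}

\begin{proof}
Since $h_y$ has support $Z_y$, Proposition \ref{key} applies whenever
$\bigcap_iU_i^\phi\ne\emptyset$. The first assertion now follows from Lemma
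\ref{deg}.1. For the second, note that if $z$ is a continuity point of
$\phi^{-1}:Z\to2^X$, then $z\in U^\phi$ for every open $U$ which meets
$\phi^{-1}(z)$.
\end{proof}

The next corollary removes the local Bronstein condition from
\cite[Theorem 1.3(2)]{LXZ}.

\begin{cor}\label{haar}
Let $X$ be a minimal system with an invariant measure, let $\phi:X\to Z$ be its
maximal equicontinuous factor, and let $h$ be the Haar measure on $Z$.
\begin{enumerate}
\item If $U_1,\dots,U_n$, $n\ge2$, are pairwise disjoint open sets and
$h(\bigcap_i\phi(\ol{U_i}))>0$, then $(U_1,\dots,U_n)$ is independent.
\item If $X$ is metrizable, the fibers of $\phi$ over a dense $G_\del$ set of
full Haar measure are IT-sets.
\end{enumerate}
\end{cor}

\begin{proof}
1.\ Apply Proposition \ref{key} with $Y$ a point, and use (\ref{so}).

2.\ Fix a countable base for $X$. For each tuple of pairwise disjoint basic sets
which is not independent, remove $\bigcap_i\phi(\ol{U_i})$ from $Z$. Each of
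these countably many sets is closed and null, hence nowhere dense. The fibers
over the remaining points are IT-sets.
\end{proof}

\section{Some properties of random walks on minimal systems}\label{rw-sec}

Fix a generating measure $m$ on $\Ga$. For $A\subset\Ga$ let
$$
\tet(A)=\lim_n\frac1n\sum_{j=1}^nm^{*j}(A),
$$
the limit being taken along a fixed free ultrafilter. We view $\tet$ as a measure
on $\beta\Ga$, giving the clopen set $\ol A$ the mass $\tet(A)$. Then
\begin{equation}\label{stat}
\sum_\ga m(\ga)\,\tet(B\ga^{-1})=\tet(B)
\end{equation}
for clopen sets, and hence for all Borel sets, $B\subset\beta\Ga$. For subsets
$V,U$ of a system put $N(V,U)=\{\ga:\ga V\cap U\ne\emptyset\}$. For open $U$ and
a point $x$ define
$$
T_U(x)=\bigcap\{\ol{N(V,U)}:V\text{ is an open neighborhood of }x\}
\subset\beta\Ga .
$$
This closed set satisfies $T_U(\ga x)=T_U(x)\ga^{-1}$ and, by the regularity of
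$\tet$,
$$
\tet(T_U(x))=\inf_{V\ni x}\tet(N(V,U)).
$$
These quantities are random walk analogues of the densities which define mean
sensitive tuples for amenable groups; compare \cite{LXZ}.

\begin{lem}\label{visit}
Let $\nu$ be an ergodic stationary measure on any system, and let $V,B$ be Borel
sets with $\nu(V)>0$. Then $\tet(N(V,B))\ge\nu(B)$.
\end{lem}

\begin{proof}
For $x\in V$ we have
$P^j\ch_B(x)=m^{*j}\{\ga:\ga x\in B\}\le m^{*j}(N(V,B))$. Average over
$j\le n$, integrate over $V$, and use (\ref{met}).
\end{proof}

\begin{lem}\label{cont}
Let $X$ be minimal and $U\subset X$ open. Then
$$
d_U(x,x')=\tet\big(T_U(x)\,\triangle\,T_U(x')\big)
$$
is a continuous pseudometric on $X$, and
$\sum_\ga m(\ga)\,d_U(\ga x,\ga x')=d_U(x,x')$.
\end{lem}

\begin{proof}
The identity follows from (\ref{stat}). For the same reason the upper
semicontinuous function $u(x)=\tet(T_U(x))$ satisfies $Pu=u$, so it is a constant
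$c$. Given $x$ and $\ep>0$, choose an open $V\ni x$ with $\tet(N(V,U))<c+\ep$.
For $x'\in V$, both $T_U(x)$ and $T_U(x')$ are subsets of $\ol{N(V,U)}$ of
measure $c$. Hence $d_U(x,x')<2\ep$.
\end{proof}

\begin{prop}\label{rw-ind}
Let $U_1,\dots,U_n$, $n\ge2$, be pairwise disjoint open subsets of a minimal
system $X$, and put $T(x)=\bigcap_iT_{U_i}(x)$. If $\tet(T(x))>0$ for some $x$,
then $(U_1,\dots,U_n)$ is independent.
\end{prop}

\begin{proof}
Call $(V_s)_{s\in I}$ good if there are $x_s\in V_s$ with
$\tet(\bigcap_sT(x_s))>0$. By assumption $(X)$ is good. Given a good family,
Lemma \ref{cont} yields open sets $V'_s$, with $x_s\in V'_s\subset V_s$, such
that $\tet(\bigcap_{s,i}T(x_{s,i}))>0$ for every choice of points
$x_{s,i}\in V'_s$, $i\le n$. The clopen set $\bigcap_{s,i}\ol{N(V'_s,U_i)}$
contains $\bigcap_sT(x_s)$. It is therefore nonempty and contains some
$\ga\in\Ga$. Choosing $x_{s,i}\in V'_s\cap\ga^{-1}U_i$ we see that
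$(V_s\cap\ga^{-1}U_i)_{s,i}$ is good. Now apply Lemma \ref{tree}.
\end{proof}

\begin{thm}\label{count}
A minimal system $X$ with $\ind(X)\le k$ has at most $k$ ergodic $m$-stationary
measures.
\end{thm}

\begin{proof}
Let $\nu_1,\dots,\nu_n$, $n\ge2$, be distinct ergodic stationary measures. They
are mutually singular, so there are open sets $U_i$ with pairwise disjoint
closures and $\nu_i(U_i)>1-1/n$. Each $\nu_i$ has full support, and Lemma
\ref{visit} gives $\tet(T_{U_i}(x))>1-1/n$ for every $x$. Thus $\tet(T(x))>0$,
and $n\le k$ by Proposition \ref{rw-ind}.
\end{proof}

We return to the setting of Section \ref{sat-sec}: $\pi=\sig\circ\phi:X\to Y$ is
a RIM extension of minimal systems with section $\la$.

\begin{lem}\label{vanish}
For every open $U\subset X$ the pseudometric $d_U$ vanishes on $R_\phi$.
\end{lem}

\begin{proof}
Write $d=d_U$ and consider the continuous function
$q(x)=\int d(x,w)^2\,d\la_{\pi(x)}(w)$. The equivariance of $\la$ and the
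identity in Lemma \ref{cont} give
$$
Pq(x)-q(x)=\int\sum_\ga m(\ga)\big(d(\ga x,\ga w)-d(x,w)\big)^2
\,d\la_{\pi(x)}(w)\ \ge 0 .
$$
By the maximum principle $q$ is constant, so the integral is zero. Hence
$d(\ga x,\ga w)=d(x,w)$ for all $x\in X$, $w\in S_{\pi(x)}$ and
$\ga\in\supp m$, and then for all $\ga\in\Ga$. It follows that
$$
D(x,x')=\int|d(x,w)-d(x',w)|\,d\la_{\pi(x)}(w)
$$
is a continuous invariant function on $R_\pi$ which is a pseudometric on each
fiber. By (B) it vanishes on $R_\phi$.

Let $z\in Z_y$, and use (\ref{onto}) to choose $w\in S_y$ with $\phi(w)=z$. For
each $x\in\phi^{-1}(z)$ we have $D(x,w)=0$, so the functions $d(x,\cdot)$ and
$d(w,\cdot)$ agree on $S_y$. Evaluating at $w$ we get $d(x,w)=0$. The triangle
inequality completes the proof.
\end{proof}

\begin{thm}\label{rw-reg}
Suppose that $\deg\phi<\infty$ and that $\nu$ is an $m$-stationary measure on
$Z$. Let $U_1,\dots,U_n$, $n\ge2$, be pairwise disjoint open subsets of $X$, and
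let $A_i\subset U_i$ be closed. If $C=\bigcap_i\phi(A_i)$ has positive $\nu$
measure, then $(U_1,\dots,U_n)$ is independent.
\end{thm}

\begin{proof}
The function $\nu\mapsto\nu(C)$ is affine and upper semicontinuous, so its
maximum over the stationary measures is attained at an extreme point. We may
thus assume that $\nu$ is ergodic.

Let $\{x_1,\dots,x_r\}$ be a finite member of $\Fcal_\phi$ and let $V_a\ni x_a$
be open. The set $O=\{z:\phi^{-1}(z)\subset V_1\cup\dots\cup V_r\}$ is open and
nonempty. If $z\in O$ and $\ga z\in C$, then $\ga\phi^{-1}(z)$ meets every $U_i$.
Therefore
$$
N(O,C)\subset\bigcap_{i=1}^n\bigcup_{a=1}^rN(V_a,U_i).
$$
By Lemma \ref{visit} the right hand side has $\tet$ measure at least $\nu(C)$.
Letting each $V_a$ shrink to $x_a$ we obtain
$$
\tet\Big(\bigcap_{i=1}^n\bigcup_{a=1}^rT_{U_i}(x_a)\Big)\ge\nu(C).
$$
The points $x_a$ lie in one fiber of $\phi$, so by Lemma \ref{vanish} the sets
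$T_{U_i}(x_a)$ and $T_{U_i}(x_1)$ differ by a $\tet$-null set. Hence
$\tet(\bigcap_iT_{U_i}(x_1))>0$, and Proposition \ref{rw-ind} applies.
\end{proof}

\section{Bounded independence implies finite degree and regularity}
\label{main-sec}

\begin{thm}\label{main}
Let $\Ga$ be any group and $(X,\Ga)$ a minimal system with
$\ind(X)\le k<\infty$. Form the diagram
$$
X\overset{\eta}{\longleftarrow}\tilde X\overset{\phi}{\longrightarrow}Z
\overset{\sig}{\longrightarrow}Y
$$
as in {\rm(A)} and {\rm(B)}, so that $\eta$ is a strongly proximal extension,
$\sig$ is an equicontinuous extension and $Y$ is a strongly proximal system.
Then:
\begin{enumerate}
\item $\deg\phi\le k$. If $X$ is metrizable, $\phi$ is almost $r$-to-1 for some
$r\le k$.
\item For every generating measure $m$ on $\Ga$, the system $X$ has at most $k$
ergodic $m$-stationary measures, and $\phi$ is $k$-regular for every
$m$-stationary measure on $Z$.
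\item If $X$ has an invariant measure, then $\tilde X=X$ and $Z$ is its maximal
equicontinuous factor. The map $\phi$ is $k$-regular for the Haar measure $h$,
and $X$ has at most $k$ ergodic invariant measures.
\end{enumerate}
When $X$ is metrizable, the regularity in {\rm 2} and {\rm 3} means that almost
every fiber of $\phi$ has at most $k$ points.
\end{thm}

\begin{proof}
The results of the preceding sections apply to the RIM extension
$\pi=\sig\circ\phi:\tilde X\to Y$.

1.\ If $\deg\phi\ge k+1$, then by Corollary \ref{generic} a fiber of $\phi$
contains an IT-set with $k+1$ points. As $\eta$ is injective on this fiber, $X$
also contains an IT-set with $k+1$ points, contrary to the assumption. The
metric statement is Lemma \ref{deg}.3.

\br

2.\ The first assertion is Theorem \ref{count}. For the second, let $\nu$ be
stationary on $Z$, and suppose that $A_0,\dots,A_k\subset\tilde X$ are pairwise
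disjoint closed sets for which $C=\bigcap_i\phi(A_i)$ has positive measure.
Choose $y\in Y$ such that $\nu(C\cap\sig^{-1}(G))>0$ for every closed
neighborhood $G$ of $y$; such a point exists by compactness. The sets
$\eta(A_i\cap\pi^{-1}(y))$ are pairwise disjoint. By compactness again, there is
a closed neighborhood $G$ of $y$ such that the sets $A'_i=A_i\cap\pi^{-1}(G)$
have pairwise disjoint images under $\eta$. Choose open sets
$U_i\supset\eta(A'_i)$ with pairwise disjoint closures.

Now $\bigcap_i\phi(A'_i)=C\cap\sig^{-1}(G)$ has positive measure, and
$\deg\phi<\infty$ by part 1. By Theorem \ref{rw-reg} the tuple
$(\eta^{-1}U_0,\dots,\eta^{-1}U_k)$ is independent. Then so is
$(\ol{U_0},\dots,\ol{U_k})$, which contradicts $\ind(X)\le k$.

\br

3.\ Here $Y$ is a point. Pairwise disjoint closed sets $A_0,\dots,A_k$ have open
neighborhoods with pairwise disjoint closures, so $k$-regularity follows from
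Corollary \ref{haar}.1. If $\mu_0,\dots,\mu_k$ were distinct ergodic invariant
measures, we could find pairwise disjoint closed sets $A_i$ with
$\mu_i(A_i)>k/(k+1)$. Since $\phi_*\mu_i=h$, we would have
$h(\phi(A_i))>k/(k+1)$ for every $i$, and hence $h(\bigcap_i\phi(A_i))>0$. This
is impossible.
\end{proof}

For amenable $\Ga$ an invariant measure always exists, so parts 1 and 3 prove
Conjecture 1 of \cite{HLSY}. In the tame case we can say more.

\begin{thm}\label{tame}
Let $\Ga$ be any group and $(X,\Ga)$ a tame minimal system. Then, in the diagram
of Theorem \ref{main}:
\begin{enumerate}
\item The systems $\tilde X$, $Z$ and $Y$ are tame, and $\phi$ is highly
proximal. If $X$ is metrizable, $\phi$ is almost 1-1.
\item For every generating $m$, each of $X,\tilde X,Z,Y$ has a unique
$m$-stationary measure. We have $\nu_Z=\int h_y\,d\nu_Y(y)$, the map $\phi$ is
$1$-regular for $\nu_Z$, and $\phi:(\tilde X,\nu_{\tilde X})\to(Z,\nu_Z)$ induces
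an isomorphism of measure algebras.
\item Every $m$-stationary measure on $Y\times Y$ is carried by the diagonal. If
$X$ is metrizable, $(Y,\nu_Y)$ is an $m$-boundary: almost every path
$\ga_1\ga_2\cdots\ga_n$ of the random walk contracts $\nu_Y$ to a point mass.
\item If $X$ has an invariant measure, then it has only one, and the map onto its
maximal equicontinuous factor is highly proximal, is $1$-regular for the Haar
measure, and induces an isomorphism of measure algebras.
\end{enumerate}
\end{thm}

\begin{proof}
1.\ By Rosenthal's theorem \cite{R}, a system is tame iff for each continuous $f$
every sequence $f\circ\ga_n$ has a pointwise convergent subsequence. The
functions with this property form a closed algebra. By dominated convergence the
property passes from $f\in C(X)$ to the function $\mu\mapsto\mu(f)$ on $\Mf(X)$.
The Stone--Weierstrass theorem now shows that $\tilde X\subset X\times\Mf(X)$ is
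tame, and so are its factors. The rest is Theorem \ref{main}.1 together with
Lemma \ref{deg}.

2.\ Uniqueness follows from Theorem \ref{count}. The measure
$\int h_y\,d\nu_Y(y)$ is stationary, so it equals $\nu_Z$. Regularity is Theorem
\ref{main}.2. For real $f\in C(\tilde X)$, let $f^*(z)$ and $f_*(z)$ be the
maximum and the minimum of $f$ on $\phi^{-1}(z)$. The set $\{f_*<f^*\}$ is the
union, over rationals $a<b$, of the null sets
$\phi(\{f\le a\})\cap\phi(\{f\ge b\})$. Hence $f=f^*\circ\phi$ almost everywhere,
and $\phi$ induces an isomorphism.

3.\ For open $U\subset Y$, the set where $d_U$ attains its maximum on $Y\times Y$
is closed and invariant, by Lemma \ref{cont} and the maximum principle. Since $Y$
is proximal, this set meets the diagonal. So $d_U\equiv0$.

Suppose that an ergodic stationary measure $\xi$ on $Y\times Y$ is not carried by
the diagonal. Then $\xi(U_1\times U_2)>0$ for some open sets with disjoint
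closures. Take $(y_1,y_2)\in\supp\xi$. Lemma \ref{visit}, applied to the
neighborhoods $V_1\times V_2$ of this point, gives
$\tet(T_{U_1}(y_1)\cap T_{U_2}(y_2))>0$. As $d_{U_2}\equiv0$, we may replace $y_2$
by $y_1$. By Proposition \ref{rw-ind} the pair $(U_1,U_2)$ is independent,
whereas $Y$ is tame. The first assertion now follows from the Krein--Milman
theorem.

In the metric case the limits $\nu_\omega=\lim\ga_1\cdots\ga_n\nu_Y$ exist for
almost every path $\omega$, by the martingale convergence theorem, and the
expectation of $\nu_\omega\times\nu_\omega$ is stationary (see \cite{FG}). It is
carried by the diagonal, so almost every $\nu_\omega$ is a point mass.

4.\ Use parts 1 and 3 of Theorem \ref{main}, and argue as in part 2 above.
\end{proof}

\begin{rmk}
The bounds in Theorem \ref{main} are attained for every $k$. Let $Z$ be an
infinite odometer and let the metabelian group $C(Z,\Z/k\Z)\rtimes\Z$ act on
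$X=Z\times\Z/k\Z$ by the maps $(z,a)\mapsto(z+1,a)$ and
$(z,a)\mapsto(z,a+f(z))$. This system is minimal. Any two points over the same
$z$ are regionally proximal, so $Z$ is the maximal equicontinuous factor and
$\deg\phi=k$. Every IT-set lies in a fiber of $\phi$, whence $\ind(X)=k$.
Similarly, the irregular Oxtoby systems on $k$ symbols of Williams \cite{W} have
$k$ ergodic measures and fibers with at most $k$ points.

The extension $\eta$ cannot be omitted, even for $k=1$; see \cite{G18}. Nor can
the degree and condition (\ref{reg}) be replaced by statements about individual
fibers when $X$ is not metrizable. An irrational rotation of the double circle,
in which every point is split in two, is tame and minimal, and all its fibers
over the circle have two points.
\end{rmk}

Corollary \ref{haar} needs no finiteness assumption, and it is natural to ask
whether the hypothesis $\deg\phi<\infty$ can be removed from Theorem
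\ref{rw-reg}. Our last example shows that it cannot.

\begin{exa}
{\em There is a RIM extension $\pi:X\to Y$ of minimal metric systems, with $Y$
strongly proximal and $Z=Y$, such that the fibers over a set of positive
stationary measure are not IT-sets.}

Let $\Ga$ be the free group on two generators, $Y$ its boundary, and $\nu$ the
harmonic measure of the simple random walk. Let $(W,S)$ be a weakly mixing minimal
Cantor $\Z$-system with invariant measure $\mu$, on which $\Ga$ acts through an
epimorphism onto $\Z$. The kernel acts minimally on $Y$, so $Y\times W$ is
minimal. Fix $a\in W$ and put $b=Sa$. The distances between $\ga a$ and $\ga b$
are bounded away from zero.

Take a closed nowhere dense $C\subset Y$ with $\nu(C)>0$. Choose pairwise disjoint
cylinders $I_n\subset Y\setminus C$, given by words of lengths $\ell_n\to\infty$,
such that those with odd indices, and also those with even indices, accumulate
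exactly on $C$. Let $B_n$ be a clopen neighborhood of $a$ for odd $n$, and of $b$
for even $n$, with $\diam(\ga^{-1}B_n)<1/\ell_n$ whenever the word length $|\ga|$
is at most $2\ell_n$. The sets
$$
A_1=(C\times\{a\})\cup\bigcup_{n\text{ odd}}I_n\times B_n,\qquad
A_2=(C\times\{b\})\cup\bigcup_{n\text{ even}}I_n\times B_n
$$
are disjoint, and each is the closure of its interior.

We claim that $(A_1,A_2)$ is not independent. Suppose that it is, with the
sequence $(\ga_t)$. We may assume that $\ga_t^{-1}\to\zeta\in Y$,
$\ga_t^{-1}a\to a'$ and $\ga_t^{-1}b\to b'$; then $a'\ne b'$. For
$s\in\{1,2\}^\N$ pick $(y_s,w_s)\in\bigcap_t\ga_t^{-1}A_{s_t}$. These points are
distinct. If $y_s=y_{s'}$ and $s_t\ne s'_t$, then $\ga_ty_s\in C$, so
$w_s\in\Ga a$. Thus $y_s=\zeta$ for at most countably many $s$. We can therefore
choose $s$, taking both values infinitely often, so that $y_s\ne\zeta$ and
$y_{s'}\ne\zeta$, where $s'=3-s$.

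For large $t$ the words $\ga_ty_s$ and $\ga_ty_{s'}$ have a common prefix of
length at least $|\ga_t|/2$. If $\ga_ty_s\in I_n$ then $\ga_ty_{s'}\notin I_n$,
and so $\ell_n>|\ga_t|/2$. Consequently $w_s$ is within $2/|\ga_t|$ of
$\ga_t^{-1}a$ if $s_t=1$, and of $\ga_t^{-1}b$ if $s_t=2$. This is also true when
$\ga_ty_s\in C$. In the limit $a'=w_s=b'$, a contradiction.

The map $p\mapsto(\ch_{A_i}(\ga p))_{i,\ga}$ from $Y\times W$ to
$\{0,1\}^{\{1,2\}\times\Ga}$ is continuous at each point of the dense invariant
set $G=Y\times(W\setminus\Ga a)$. Let $X$ be the closure of its graph over $G$.
Then $X$ is a minimal extension of $Y\times W$, 1-1 over $G$, and it contains
disjoint clopen sets $\tilde A_1,\tilde A_2$ which project onto $A_1,A_2$. The
measure $\del_y\times\mu$ is carried by $G$, so it has a unique lift $\la_y$ to
$X$. By uniqueness $y\mapsto\la_y$ is continuous and equivariant, and
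$\pi:X\to Y$ is RIM.

An intermediate equicontinuous extension of $Y$ is a factor of $Y\times W$,
because $X\to Y\times W$ is proximal. It is then trivial, because the weak mixing
of $W$ makes every pair in a fiber of $Y\times W\to Y$ regionally proximal
relative to $Y$. So $Z=Y$. Finally, for $y\in C$ the fiber $X_y$ meets both
$\tilde A_1$ and $\tilde A_2$, and this pair is not independent.
\end{exa}

\end{document}
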